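\documentclass[11pt]{amsart}

\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aa}{\mathbb A}
\newcommand{\CN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
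\newcommand{\0}{\emptyset}
\newcommand{\sub}{\subseteq}
\renewcommand{\phi}{\varphi}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\title{Pseudolinearity and Very Ampleness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the pseudolinearity conjecture for simple theories: a regular type (for example, a type of SU-rank one) with a family of plane curves of dimension at least two has such families of arbitrarily large dimension. The proof does not use the group configuration. We then apply the same construction to obtain an analogue of Lagrange interpolation in non-locally modular strongly minimal sets. We deduce that every such set has a canonical very ample quotient, that very ampleness is preserved under internality, and that Zilber's pseudoplane can always be found on the square of a strongly minimal set. This answers the questions of Castle and Hasson \cite{CH}. Finally, we characterize very ampleness by the simplicity of the group of strong automorphisms.
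\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The geometry of a type of rank one is measured by its families of plane curves. In a vector space these families have dimension at most one, while in an algebraically closed field the graphs of polynomials give families of every dimension. By a theorem of Buechler and Hrushovski (\cite{Bue}, \cite{HrUni}; see \cite[Chapter 5]{Pillay}), stable theories allow nothing in between: if the dimensions of the families are bounded (the type is \emph{pseudolinear}), then they are bounded by one (the type is \emph{linear}). This is a step in Hrushovski's proof that unimodular minimal sets are locally modular, and the large families it provides are a basic tool in recent work on Zilber's trichotomy, such as \cite{CHY}. In the proof one composes curves until a group configuration appears, and then finds a field using the classification of group actions on minimal sets.

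The corresponding statement for simple theories is Kim's \emph{pseudolinearity conjecture} (see \cite[Conjecture 4.1]{BFM}). Toma\v{s}i\'c and Wagner \cite{TW} proved it for finitely based regular types in $\omega$-categorical theories, as one of the main applications of the group configuration theorem for simple theories \cite{BTW}. Their result was used by Baldwin, Freitag and Mutchnik in the proof of Koponen's conjecture \cite{BFM}. An approach through generic pairs was studied by Vassiliev \cite{Vas10}. Our first result is the conjecture in full, for all regular types (Theorem \ref{T: pseudolinearity}):

\begin{introtheorem}\label{I: pseudo}
In a simple theory, every pseudolinear regular type is linear.
\end{introtheorem}

Linear types of SU-rank one are 1-based (\cite{dPK}, \cite{Vas03}). So a type of SU-rank one is either 1-based, or has plane curves whose canonical bases have arbitrarily large SU-rank.

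A large family of curves may still fail to tell points apart. For Zariski geometries, Hrushovski and Zilber \cite{HZ} called a family separating the points of the plane \emph{very ample}. They showed that a very ample Zariski geometry is an algebraic curve, and that every non-locally modular one is a finite cover of a canonical algebraic curve. Castle and Hasson \cite{CH} extended the notion to arbitrary strongly minimal sets: $X$ is very ample if it has a definable family of plane curves in which the curves through any two distinct points of $X^2$ form a subfamily of codimension at least two. They proved that this holds exactly when a generic subset of $X^2$ is the set of points of a definable pseudoplane, and they left the following questions open. Is very ampleness preserved under internality? Is there a very ample set internal to every non-locally modular strongly minimal set $X$, and can it be taken to be a quotient of $X$? Can the pseudoplane of Zilber's weak trichotomy theorem always be found on the square of some strongly minimal set? (See \cite[Questions 3.25 and 3.30, and \S 1]{CH}.) They obtained very ample quotients in the presence of a field, of a group structure on $X$, or of elimination of imaginaries.

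We show that all the answers are positive. Thus the canonical quotient of Hrushovski and Zilber has a counterpart in every non-locally modular strongly minimal set, including those which interpret no infinite group \cite{HrNew}. The precise statement is as follows (Theorem \ref{T: quotient}):

\begin{introtheorem}\label{I: quotient}
Let $X$ be a non-locally modular strongly minimal set, definable over $A$ in a stable theory. There is an $A$-definable equivalence relation $\sim$ on $X$, with finite classes, such that:
\begin{enumerate}
\item $Y=X/{\sim}$ is very ample.
\item A strongly minimal set non-orthogonal to $X$ is very ample if and only if it is internal to $Y$.
\item If $E$ is a definable equivalence relation on $X$ with finite classes, then $X/E$ is very ample if and only if $\sim$ refines $E$ outside a finite set.
\item Every strongly minimal $C\sub X^2$ with $\dim(\Cb(C)/A)\geq 2$ is, up to a finite set, the preimage of a curve in $Y^2$.
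\end{enumerate}
\end{introtheorem}

Behind Theorem \ref{I: quotient} is an interpolation theorem. It applies to any number of points, in any dimension, and the points need not be generic or independent (Theorem \ref{T: interpolation} and Corollary \ref{C: definable}):

\begin{introtheorem}\label{I: interpolation}
Let $Y$ be a very ample strongly minimal set in a stable theory, let $Z$ be a definable set internal to $Y$, and let $k\geq 2$.
\begin{enumerate}
\item There is a definable family $\{F_s:s\in S\}$ of finite-valued relations $F_s\sub Z\times Y$ such that for all $j\le k$, all distinct $z_1,\dots,z_j\in Z$ and all $y_1,\dots,y_j\in Y$,
\[\dim\{s\in S:(z_i,y_i)\in F_s\text{ for all }i\}\leq\dim S-j,\]
with equality if $\bar y$ is generic in $Y^j$ over $\bar z$.
\item If $Z$ is stationary of dimension $n$ and $0<m<n$, there is a faithful $k(n-m)$-dimensional family of $m$-dimensional subsets of $Z$ such that any $k$ distinct points lie on only finitely many members, and any $k$ independent generic points lie on at least one.
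\end{enumerate}
\end{introtheorem}

We give two applications. First, a definable set almost internal to $Y$ is internal to $Y$ exactly when all its strongly minimal subsets are very ample (Theorem \ref{T: higher}). This is a version, with no field in sight, of the fullness criterion \cite[Theorem 2]{CH}. Second, Lascar \cite{Lascar} showed that the strong automorphism group of a countable saturated strongly minimal structure is simple modulo its bounded elements. These are known to be trivial in some cases, such as algebraically closed fields \cite{Lascar}; see also \cite{GT} for almost strongly minimal generalized polygons. We prove (Theorem \ref{T: simple}):

\begin{introtheorem}\label{I: simple}
Let $\CN$ be a countable saturated non-locally modular strongly minimal structure with $\acl(\0)$ infinite. Then $\Aut(\CN/\acl(\0))$ is a simple group if and only if $\CN$ is very ample.
\end{introtheorem}

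Let us describe the idea common to Theorems \ref{I: pseudo} and \ref{I: interpolation}. In a field, composing affine functions gives nothing new, but multiplying them does. Our substitute for multiplication is the relation saying that $r+1$ points lie on one curve of an $r$-dimensional family. We let the free coordinates of such a configuration move along curves we already have, and show that some coordinate then moves along a curve from a larger family. The only obstruction would be an addition law on these configurations, and Lemma \ref{L: key} excludes it by a dimension count. That lemma is close in spirit to the use of tensor products with the uniform matroid $U_{2,3}$ in matroid theory (\cite{LV}, \cite{BGI}), where the existence of such a product forces Ingleton's inequality. The reader interested only in Theorem \ref{I: pseudo} can stop after Section \ref{S: large}.

\section{Notation and preliminaries}\label{S: prelim}

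We work in a monster model of a simple theory. Parameter sets are small and may contain hyperimaginaries. We refer to \cite{Wagner} for simple theories and to \cite{Pillay} for stable ones. We write $\Cb(a/B)$ for the canonical base of $\tp(a/\bdd(B))$. By \cite{HKP}, it lies in $\bdd(B)$ and in the bounded closure of any Morley sequence of this type, and $a$ is independent from $B$ over it.

\subsection{Regular types}
Fix a regular Lascar strong type $p$, whose base we suppress from the notation, and let $D$ be its set of realizations. Over any set $A$, forking defines a pregeometry on $D$. For a finite tuple $a$ from $D$ we write $\dim(a/A)$ for the resulting dimension, that is, the number of $i$ such that $a_i\ind Aa_{<i}$. The \emph{$p$-closure} of $A$ is
\[\cl(A)=\{e:\text{ for all }B\supseteq A\text{ and }u\in D,\text{ if }u\ind B\text{ then }u\ind Be\}.\]
This is a closure operator, $\cl(A)$ contains $\bdd(A)$, and $\dim(a/A)$ depends only on $\cl(A)$. By regularity, an element of $D$ lies in $\cl(A)$ if and only if it forks with $A$.

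Say that a hyperimaginary $c$ has \emph{finite dimension} if $c\in\cl(b)$ for some finite tuple $b$ from $D$, and in that case put
\[\dim(c/A)=\dim(b/A)-\dim(b/Ac).\]
Lengthening $b$ does not change the right side, so this is well defined, and it is clearly additive: $\dim(cc'/A)=\dim(c/A)+\dim(c'/Ac)$. It vanishes if $c\in\cl(A)$. If $A\sub B$, then choosing $b\ind_{Ac}B$ shows that $\dim(c/B)\leq\dim(c/A)$, with equality if $c\ind_AB$. This dimension is the usual $p$-weight (see \cite{dP}, \cite{Wagner}); we will need only the properties just listed.

\subsection{Plane curves}

\begin{definition}
A \emph{plane curve} in $p$ is an amalgamation base $\tp(a/c)$ with canonical base $c$, such that $a\in D^2$, $\dim(a/c)=1$ and $a\ind_c\cl(c)$. Its \emph{rank} is $\dim(c)$ if $c$ has finite dimension, and $\infty$ otherwise. The type $p$ is \emph{pseudolinear} if there is a finite bound on the ranks of its plane curves, and \emph{linear} if $1$ is such a bound.
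\end{definition}

If $a\in D^2$, $\dim(a/C)=1$ and $a\ind_C\cl(C)$, then the type of $a$ over $\Cb(a/C)$ is a plane curve. So the definition concerns, as usual, the $p$-weights of canonical bases of weight one types of pairs over $p$-closed sets. (Restricting the $p$-closure to $p$-simple elements makes no difference, as these canonical bases are $p$-internal.) If $p$ has SU-rank one, the condition $a\ind_c\cl(c)$ is automatic and the rank of the curve is $\mathrm{SU}(c)$.

The next two lemmas are standard. We include proofs for completeness.

\begin{lemma}\label{L: cb}
Let $\tp(a/c)$ be a plane curve. If $\dim(a/A)=\dim(a/Ac)=1$, then $c\in\cl(A)$.
\end{lemma}
\begin{proof}
We first check that if $B_0\sub B$ and $\dim(a/B_0)=\dim(a/B)=1$, then $\Cb(a/B)\in\cl(B_0)$. Let $B'\supseteq B_0$, and let $u\in D$ with $u\ind B'$. Take a Morley sequence $(a_i)$ in $\tp(a/\bdd(B))$, independent from $B'u$ over $B$. Then
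\[\dim(a_1\dots a_n/B'u)\geq n\geq\dim(a_1\dots a_n/B')\]
for all $n$. By additivity $u\ind B'a_1\dots a_n$ for all $n$, so $u\ind B'\Cb(a/B)$, as required.

Now let $e=\Cb(a/Ac)$. By the above, $e\in\cl(c)\cap\cl(A)$. From $e\in\cl(c)$ we get $a\ind_ce$, and so $a\ind_cA$. Hence $c\in\bdd(e)\sub\cl(A)$.
\end{proof}

\begin{lemma}\label{L: points}
Let $\tp(a/c)$ be a plane curve of rank $r$.
\begin{enumerate}
\item If $a_1,\dots,a_n$ realize $\tp(a/c)$ and $\dim(a_1\dots a_n/c)=n$, then $\dim(a_1\dots a_n)=n+\min(n,r)$. If moreover $n\geq r$, then $c\in\cl(a_1\dots a_n)$.
\item If $r\geq 2$, then each coordinate of $a$ is independent from $c$, and lies in the closure of $c$ and the other coordinate.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Prolong the sequence by independent realizations. Each $\dim(a_{i+1}/a_{\leq i})$ is $1$ or $2$. If it is always $2$, then $c$ cannot have finite dimension, so $r=\infty$ and we are done. Otherwise let $i$ be least such that it is $1$. By Lemma \ref{L: cb}, $c\in\cl(a_{\leq i})$. So all later values are also $1$, and $r=2i-i=i$.

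(2) By (1), $\dim(a)=2$. If a coordinate $z$ of $a$ forks with $c$, then $\dim(a/z)=\dim(a/zc)=1$. Then $c\in\cl(z)$ by Lemma \ref{L: cb}, so $r\leq 1$. The rest follows from $\dim(a/c)=1$.
\end{proof}

\section{Families of Arbitrarily Large Dimension}\label{S: large}

In this section we prove Theorem \ref{I: pseudo}. We keep the notation of Section \ref{S: prelim}.

\subsection{Collinear Configurations}

\begin{definition}
Let $\tp(a/c)$ be a plane curve of finite rank $r\geq 2$. A \emph{collinear configuration} for it is a sequence $\ba=(a^0,\dots,a^r)$ of realizations of $\tp(a/c)$, independent over $c$.
\end{definition}

We regard $\ba$ as a tuple of $2r+2$ elements of $D$. By Lemma \ref{L: points} it has dimension $2r+1$. The following lemma is the main point of the paper. For $d=2$ it says that two independent collinear configurations cannot be `added', coordinate by coordinate, to give a third.

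\begin{lemma}\label{L: key}
Let $\ba$ be a collinear configuration for a curve of finite rank $r\geq 2$. Let $d\geq 2$, and let $\ba_0,\dots,\ba_d$ be realizations of $\tp(\ba)$, any $d$ of which have dimension $d(2r+1)$ over a set $B$. Then for one of the $2r+2$ coordinates, the corresponding entries $y_0,\dots,y_d$ of $\ba_0,\dots,\ba_d$ satisfy $\dim(y_0\dots y_d/B)=d+1$.
\end{lemma}
\begin{proof}
Suppose not. For each coordinate, any $d$ of the entries $y_0,\dots,y_d$ have dimension $d$ over $B$. So for every coordinate and every $i$,
\begin{equation}\label{E: circuit}
y_i\in\cl(B\cup\{y_l:l\neq i\}).
\end{equation}
Choose $c_i$ with $\tp(\ba_ic_i)=\tp(\ba c)$. Write $\ba_i=(x_i,b_i)$, where $x_i$ is the copy of $a^0$ and $b_i$ is the copy of $(a^1,\dots,a^r)$. Let $e_i\in D^r$ list the first coordinates of the $r$ points of $b_i$. By Lemma \ref{L: points},
\[c_i\in\cl(b_i),\qquad b_i\in\cl(c_ie_i),\qquad\dim(x_i/b_i)=1.\]
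Put $G=Bb_1x_2\dots x_d$.

\begin{claim}
$c_0\in\cl(G)$.
\end{claim}
\begin{proof}
Let $H=Bb_1\ba_2\dots\ba_d\supseteq G$. Since $\dim(\ba_1/B\ba_2\dots\ba_d)=\dim(\ba_1)$, we have
\[\dim(x_1/H)=\dim(x_1/G)=\dim(x_1/b_1)=1.\]
By \eqref{E: circuit}, $\cl(Gx_0)=\cl(Gx_1)$, so $\dim(x_0/H)=\dim(x_0/G)=1$ as well. By \eqref{E: circuit} again, $b_0\in\cl(H)$, and so $c_0\in\cl(H)$. Hence $\dim(x_0/Gc_0)=1$, and Lemma \ref{L: cb} applies.
\end{proof}

Now let $B'=B\cup\{\ba_i:i\neq 0,2\}$ and $K=B'x_2e_2$. Then $G\sub K$, so $c_0\in\cl(K)$. As $K$ contains $e_1,\dots,e_d$, \eqref{E: circuit} gives $e_0\in\cl(K)$. Therefore $b_0\in\cl(K)$. So $\cl(K)$ contains $b_i$ for all $i\neq 2$, and by \eqref{E: circuit} it also contains $b_2$. We conclude that
\[2r+1=\dim(\ba_2/B')\leq\dim(x_2e_2)\leq r+2,\]
contradicting $r\geq 2$.
\end{proof}

\subsection{The Pseudolinearity Conjecture}

Theorem \ref{I: pseudo} is an immediate consequence of the following:

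\begin{theorem}\label{T: pseudolinearity}
If $p$ has a plane curve of finite rank $d\geq 2$, then it has a plane curve of rank at least $d+1$.
\end{theorem}
\begin{proof}
Let $\tp(a/c)$ be the given curve, and let $\ba$ be a collinear configuration for it. Put $m=2d+1$, and choose independent entries $v_1,\dots,v_m$ of $\ba$, so that $\ba\in\cl(v_1\dots v_m)$. We will make all the $v_j$ depend on a single new variable $z$.

The two coordinates of $a$ are independent realizations of $p$. So for each $j$ there is a realization $z^j$ of $p$, independent from $v_j$, with $\tp(z^jv_j)=\tp(a)$. By repeated use of the independence theorem there is $z\in D$, independent from $v_1\dots v_m$, with $\tp(zv_j)=\tp(a)$ for all $j$. Choose successively $s_1,\dots,s_m$ with
\[\tp(zv_js_j)=\tp(ac)\qquad\text{and}\qquad s_j\ind_{zv_j}\ba s_{<j},\]
and let $s=(s_1,\dots,s_m)$. Since $\dim(c/a)=d-1$, we get
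\[\dim(z\ba s)=1+m+m(d-1)=md+1.\]
On the other hand $\dim(s)\leq md$, and $\ba\in\cl(zs)$ because $v_j\in\cl(zs_j)$. Thus
\[\dim(s)=md\qquad\text{and}\qquad\dim(z/s)=\dim(z\ba/s)=1.\]

By local character there is a boundedly closed set $C$ with $s\in C\sub\cl(s)$ and $z\ba\ind_C\cl(C)$. Let $z_0\ba_0,\dots,z_d\ba_d$ be realizations of $\tp(z\ba/C)$, independent over $C$, and let $B=\{z_0,\dots,z_d\}$.

\begin{claim}
Any $d$ of the $\ba_i$ have dimension $md$ over $B$.
\end{claim}
\begin{proof}
Let $I\sub\{0,\dots,d\}$ have $d$ elements, and let $v_{ij}$ be the copy of $v_j$ in $\ba_i$. For fixed $j$, the pairs $(z_i,v_{ij})$ with $i\in I$ realize the curve $\tp(zv_j/s_j)$, and together have dimension $d$ over $s_j$. By Lemma \ref{L: points}, $s_j$ lies in their closure. So $s\in\cl((z_i\ba_i)_{i\in I})$, and
\[\dim((z_i\ba_i)_{i\in I})=\dim(s)+d=md+d.\]
The remaining element of $B$ is independent from this tuple, and $\dim(B)=d+1$. The claim follows by additivity.
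\end{proof}

By Lemma \ref{L: key}, $\ba$ has an entry $y$ whose copies satisfy $\dim(y_0\dots y_d/B)=d+1$. Let $c'=\Cb(zy/C)$. Then $\tp(zy/c')$ is a plane curve. Its realizations $(z_0,y_0),\dots,(z_d,y_d)$ have dimension $d+1$ over $c'$ and dimension $2(d+1)$ over $\0$. By Lemma \ref{L: points}, its rank is at least $d+1$.
\end{proof}

\begin{example}
Take the family of lines in an algebraically closed field, so that $\ba$ is a triple of collinear points. The proof makes five of its six coordinates into generic affine functions of $z$. The sixth is then the quotient of a quadratic polynomial by an affine one, and its graph is the new curve.
\end{example}

\section{Interpolation in Strongly Minimal Sets}

Theorem \ref{T: pseudolinearity} gives curves through many independent generic points. We now refine the construction to handle points which are merely distinct. \textbf{From now on the theory is stable, and $X$ is a non-locally modular strongly minimal set, defined over a small model $M$ whose elements are named by constants.} We work with imaginaries, and all elements considered lie in $\Aa=\acl(X)$. Any definable set almost internal to $X$, and in particular any strongly minimal set non-orthogonal to $X$, is contained in $\Aa$ once $M$ is large enough. A family of $m$-dimensional sets is \emph{faithful} if distinct members meet in dimension less than $m$.

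We collect the standard properties of this setting.

\begin{fact}\label{F: basic}
\begin{enumerate}
\item On $\Aa$, Morley rank is finite, additive and definable, and agrees with the dimension attached in Section \ref{S: prelim} to the generic type of $X$. In particular, $\dim(a/b)\geq n$ is a type-definable condition on $(a,b)$. The canonical base of a strong type of an element of $\Aa$ is an element of $\Aa$.
\item Every non-empty $B$-definable subset of $\Aa$ has a point in $\acl(B)$. Every infinite $\0$-definable subset of $\Aa$ contains a $\0$-definable strongly minimal set.
\item Let $W$ be $\0$-definable and $a\ind B$. If $a\in\dcl(BW)$ then $a\in\dcl(W)$, and likewise for $\acl$. So a $\0$-definable set is internal to $W$ if and only if it is contained in $\dcl(W)$.
\item If $W\sub\Aa$ is $\0$-definable and strongly minimal, then every element of $\Aa$ is interalgebraic with a tuple from $W$.
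\item The generic type of $X$ has a plane curve of rank exactly $2$.
\end{enumerate}
\end{fact}

Here (3) and the first part of (2) hold because non-forking extensions of types over $M$ are finitely satisfiable in $M$, and (4) follows from them. For (5), take a two-dimensional family of plane curves in which each member has infinite intersection with only finitely many others. Such a family can be defined over $M$, and a component of its generic member is as required.

\subsection{Families of Maps}

\begin{definition}
Let $W,V\sub\Aa$ be type-definable over $\0$. A \emph{family of maps} from $W$ to $V$ consists of a complete type $\pi(s)$ and a formula $F(s,w,v)$, both over $\0$, such that $F_s(w)=\{v:F(s,w,v)\}$ is a finite non-empty subset of $V$ whenever $w\in W$, $s\models\pi$ and $s\ind w$.

Suppose $V=X$. We say that $F$ \emph{frees} the tuple $\bar w=(w_1,\dots,w_j)\in W^j$ if, for $s\models\pi$ with $s\ind\bar w$, every choice of $y_i\in F_s(w_i)$ satisfies $\dim(y_1\dots y_j/\bar w)=j$. We call $F$ \emph{$k$-free} if it frees every tuple of at most $k$ distinct elements of $W$.
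\end{definition}

The model to keep in mind is the family of polynomials of degree less than $k$ over a field, familiar as a family of $k$-wise independent hash functions.

\begin{remark}\label{R: families}
(1) If $F$ frees $\bar w$ and $s\ind B\bar w$, then $\dim(\bar y/B\bar w)=j$ for every choice of values, since $\bar y\in\acl(s\bar w)$. In particular, a $k$-free family on a definable set remains $k$-free when $M$ is enlarged.

(2) If $F$ frees a tuple then it frees each subtuple, since a choice of values can always be extended.

(3) If $v\in\acl(w)$, a formula isolating $\tp(v/w)$ gives a family with trivial parameter on the realizations of $\tp(w)$. We call it an \emph{algebraic map}. When composing families or taking their products, we always take the parameters to be independent.
\end{remark}

\subsection{Projection from a Point}

Our first $2$-free family comes from central projection in a pseudoplane. We recall the usual construction of the pseudoplane, in the form we need. It rests on the following observation:
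\begin{equation}\label{E: cb fixed}
\text{an automorphism fixing $b$ and preserving $\acl(B)$ setwise fixes $\Cb(b/B)$.}
\end{equation}
Indeed, such an automorphism preserves $\tp(b/\acl(B))$.

\begin{lemma}\label{L: dual}
Let $\tp(a/c)$ be a plane curve in $X$ of rank at least $2$, and let $x=\Cb(c/a)$. Then $x$ is interalgebraic with $a$, and the types $\tp(x/c)$ and $\tp(c/x)$ are stationary, with canonical bases $c$ and $x$ respectively.
\end{lemma}
\begin{proof}
The assertion about $\tp(c/x)$ holds by definition. We have $x\in\acl(a)$ and $a\ind_xc$. If $a\notin\acl(x)$, then $\dim(a/x)=\dim(a/xc)=1$. Then $\dim(x)=1$ and, by Lemma \ref{L: cb}, $c\in\acl(x)$, which is impossible. So $x$ and $a$ are interalgebraic.

By \eqref{E: cb fixed}, $x\in\dcl(ac)$, so $\tp(x/c)$ is stationary. Let $c_0\in\dcl(c)$ be its canonical base. As $a\ind_{c_0}c$, we have $c\in\acl(c_0)$. Let $c'$ be a conjugate of $c$ over $c_0$. Then $\acl(c')=\acl(c)$, and $\tp(c'/x)=\tp(c/x)$ by stationarity of $\tp(x/c_0)$. Both $c$ and $c'$ are independent from $a$ over $x$, so $\tp(c'/a)=\tp(c/a)$. Now \eqref{E: cb fixed} gives $c'=c$. Thus $c\in\dcl(c_0)$.
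\end{proof}

\begin{proposition}\label{P: projection}
There is a $\0$-definable strongly minimal set $L\sub\Aa$ carrying a $2$-free family whose parameter has dimension $2$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{L: dual} to a curve of rank $2$. Call the realizations of $\tp(x)$ \emph{points} and the realizations of $\tp(c)$ \emph{lines}, with incidence given by $\tp(xc)$. Points and lines have dimension $2$, and $\dim(x/c)=\dim(c/x)=1$. By the lemma, distinct lines determine non-parallel types of dimension one, so a point on two distinct lines is algebraic over them. Dually, a line through two distinct points is algebraic over them. By Lemma \ref{L: points} and the stationarity of $\tp(x)$, any two independent points lie on a line.

Let $z,t$ be independent points, let $l$ be a line through both, and choose $u\in X\cap\acl(l)$ outside $M$. Since $z$ and $t$ have the same strong type over $l$, $u\in\acl(z)$ would imply $u\in\acl(t)$, contradicting their independence. So $u\notin\acl(z)$, and therefore $l\in\acl(zu)$. Let $F(t,z,u)$ isolate the algebraic type $\tp(u/zt)$. This is a family of maps from the points to $X$, with parameter $t$.

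Now let $z\neq z'$ be any points, let $t\ind zz'$, and let $u\in F_t(z)$ and $u'\in F_t(z')$. There are lines $l\in\acl(zu)$ through $z,t$ and $l'\in\acl(z'u')$ through $z',t$. If $l=l'$ then $l\in\acl(zz')$, contradicting $t\ind zz'$. So $l\neq l'$, and
\[t\in\acl(ll')\sub\acl(zz'uu').\]
Hence $\dim(uu'/zz')=2$.

The conditions $t\ind zz'$ and $t\notin\acl(zz'uu')$ are type-definable. So by compactness there is a $\0$-definable set, containing all points, on which $F$ is still a family of maps and still frees all pairs of distinct elements. Take for $L$ a $\0$-definable strongly minimal subset of it.
\end{proof}

\textbf{We fix such a set $L$ for the rest of the paper.} By Remark \ref{R: families}, we may keep $L$ when enlarging $M$.

\subsection{Separating Many Points}

We need a way of merging several maps into one. Apply the family of Proposition \ref{P: projection} to three distinct elements of $L(M)$. The three values are pairwise independent, and together have dimension $2$. So there is an algebraic map from generic pairs in $X^2$ to $X$ whose value is interalgebraic with each argument over the other. Iterating it, we get for each $n\geq 1$ an algebraic map $\mu_n$ from the generic points of $X^n$ to $X$, whose value is interalgebraic with each argument over the remaining ones.

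\begin{lemma}\label{L: mixing}
Let $H$ be a family of maps from $Z$ to $W^n$, and let $G$ be a $1$-free family on $W$. Then $F=\mu_n\circ(G\times\dots\times G)\circ H$ is a family of maps from $Z$ to $X$.

Moreover, let $\bar z\in Z^j$. Suppose that for a parameter $s_0\ind\bar z$ of $H$, and every choice of $(w_i^1,\dots,w_i^n)\in H_{s_0}(z_i)$, there is $h$ such that $G$ frees $(w_1^h,\dots,w_j^h)$. Then $F$ frees $\bar z$.
\end{lemma}
\begin{proof}
Let $s_1,\dots,s_n$ be the parameters of the $n$ copies of $G$. As $G$ is $1$-free, the values of $G\times\dots\times G$ are generic in $X^n$, so $F$ is a family of maps.

Let $s=(s_0,\dots,s_n)$ be independent from $\bar z$, and let $y_i\in F_s(z_i)$, with intermediate values $w_i^l$ and $u_i^l\in G_{s_l}(w_i^l)$. Take $h$ as in the hypothesis and let $B=\bar z\cup\{s_l:0\le l\le n,\ l\neq h\}$. Then $s_h\ind B$, and $\acl(B)$ contains all the $w_i^l$ and all the $u_i^l$ with $l\neq h$. So $(u_1^h,\dots,u_j^h)$ has dimension $j$ over $B$, and is interalgebraic with $\bar y$ over $B$. Hence $\dim(\bar y/\bar z)=j$.
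\end{proof}

\begin{proposition}\label{P: free}
Every $\0$-definable set $Z\sub\dcl(L)$ carries a $k$-free family, for every $k\geq 2$.
\end{proposition}
\begin{proof}
First let $k=2$. By Fact \ref{F: basic}(2), each $z\in Z$ is definable over a tuple from $L\cap\acl(z)$. By compactness, for some $n$ there is a $\0$-definable relation $H\sub Z\times L^n$ whose fibres $H(z)$ are finite, non-empty and pairwise disjoint. (Compactness gives such a relation on each of finitely many pieces of $Z$; use constants from $L(M)$ to equalize the lengths and to label the pieces.) Values of $H$ at distinct points differ in some coordinate. So Lemma \ref{L: mixing} applies, with $G$ the $2$-free family on $L$.

Now suppose that $E$ is a $k$-free family on $Z$, where $k\geq 2$. Let $W$ be the set of generic elements of $X$, and let $\ba\in W^6$ be a collinear configuration for a curve of rank $2$. Define a family $H$ from $Z$ to $W^6$ as follows: apply five copies of $E$ to obtain a generic point of $X^5$, and then apply the algebraic map which sends five independent entries of $\ba$ to $\ba$. For $j\leq k$ distinct points, the values of $H$ have dimension $5j$ over the points. So by Lemma \ref{L: key}, for any $k+1$ distinct points and any choice of values, the entries in one of the six coordinates are independent generics of $X$. For fewer points this is true of every coordinate.

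By Theorem \ref{T: pseudolinearity} there is a plane curve $\tp(vu/c)$ in $X$ of rank at least $k+1$. Let $G(c,v,u)$ isolate $\tp(u/cv)$. By Lemma \ref{L: points}, $G$ is a family of maps on $W$, with parameter $c$, which frees every independent tuple of length at most $k+1$. So Lemma \ref{L: mixing}, applied to $H$ and $G$, gives a $(k+1)$-free family on $Z$.
\end{proof}

Finally, we remove the assumption that the parameter is independent from all the points jointly.

\begin{theorem}\label{T: interpolation}
Let $Z\sub\dcl(L)$ be $\0$-definable and let $k\geq 2$. There is a family of maps $(\pi,F)$ from $Z$ to $X$ with the following property. If $j\leq k$, the points $z_1,\dots,z_j\in Z$ are distinct, $s\models\pi$ is independent from each $z_i$ separately, and $y_i\in F_s(z_i)$, then
\begin{equation}\label{E: interpolation}
\dim(s/\bar z\bar y)\leq\dim(s)-j.
\end{equation}
\end{theorem}
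\begin{proof}
Let $G$ be $k$-free on $Z$, and let $F$ be given by Lemma \ref{L: mixing}, with $H$ the diagonal map $Z\to Z^k$. So $s=(s_1,\dots,s_k)$, and $y_i$ is a value of $\mu_k$ at $(u_i^1,\dots,u_i^k)$, where $u_i^h\in G_{s_h}(z_i)$.

If every $s_h$ forks with $\bar z$, then already $\dim(s/\bar z)\leq\dim(s)-k$. Otherwise, fix $h$ with $s_h\ind\bar z$, and let $s'$ list the other parameters. As $G$ is $k$-free, $\dim(s_h/\bar zu_1^h\dots u_j^h)=\dim(s_h)-j$. Each $u_i^h$ lies in $\acl(\bar z\bar ys')$. Therefore
\[\dim(s/\bar z\bar y)\leq\dim(s')+\dim(s_h/\bar z\bar ys')\leq\dim(s)-j.\qedhere\]
\end{proof}

\section{The Very Ample Quotient}

In this section we show that the level sets of the maps in Theorem \ref{T: interpolation} form very ample families, and deduce Theorems \ref{I: quotient} and \ref{I: interpolation}.

\subsection{Very Ampleness of Higher Order}

\begin{definition}
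Let $q=\tp(a/c)$ be a non-algebraic stationary type with canonical base $c$, and suppose that its \emph{codimension} $\rho=\dim(a)-\dim(a/c)$ is positive. We call $q$ a \emph{$k$-very ample} extension of $\tp(a)$ if
\[\dim(c/a_1\dots a_j)\leq\dim(c)-j\rho\]
for all $j\leq k$ and all distinct realizations $a_1,\dots,a_j$ of $q$.
\end{definition}

This property is preserved when $M$ is enlarged independently from $c$. For plane curves and $k=2$ it is the notion of \cite{CH}. That is, by \cite[Lemma 3.11 and Corollary 3.21]{CH}, a strongly minimal set $Z$ is very ample if and only if, over some model, the generic type of $Z^2$ has a $2$-very ample extension.

\begin{proposition}\label{P: existence}
Let $a\in\dcl(L)$ have dimension $n$, let $0<\rho<n$ and let $k\geq 2$. Then $\tp(a)$ has a $k$-very ample extension of codimension $\rho$.
\end{proposition}
\begin{proof}
Take a $\0$-definable $Z\sub\dcl(L)$ containing $a$, and take $(\pi,F)$ as in Theorem \ref{T: interpolation}.

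\begin{claim}
If $a\notin\acl(B)$, $s\models\pi$, $s\ind Ba$ and $y\in F_s(a)$, then $\dim(a/Bsy)=\dim(a/B)-1$.
\end{claim}
\begin{proof}
It suffices to see that $y\notin\acl(Bs)$. Otherwise, let $a'$ realize $\stp(a/Bs)$ independently from $a$ over $Bs$. Then $a'\neq a$, $s\ind aa'$ and $y\in F_s(a)\cap F_s(a')$. So $\dim(s/aa'y)\geq\dim(s)-1$, contradicting \eqref{E: interpolation}.
\end{proof}

Let $s_1,\dots,s_\rho$ realize $\pi$, with $a,s_1,\dots,s_\rho$ independent. Choose $y_h\in F_{s_h}(a)$, and let $t=(s_1,y_1,\dots,s_\rho,y_\rho)$. By the claim $\dim(a/t)=n-\rho$, and so $\dim(t)=\rho+\sum_h\dim(s_h)$. If $\bar a$ is a tuple of $j\leq k$ distinct realizations of $\stp(a/t)$, then by \eqref{E: interpolation}
\[\dim(t/\bar a)\leq\rho+\sum_h\dim(s_h/\bar ay_h)\leq\dim(t)-j\rho.\]
Let $c=\Cb(a/t)$. Any tuple of distinct realizations of $\tp(a/c)$ is conjugate over $c$ to a tuple $\bar a$ with $\bar a\ind_ct$. The entries of $\bar a$ then realize $\stp(a/t)$, and
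\[\dim(c)-\dim(c/\bar a)=\dim(\bar a)-\dim(\bar a/t)=\dim(t)-\dim(t/\bar a).\]
So $\tp(a/c)$ is $k$-very ample.
\end{proof}

The family obtained in this way can be cut down to the smallest possible dimension. The next argument plays the role of \cite[Proposition 6.1]{CH}.

\begin{proposition}\label{P: cut}
In Proposition \ref{P: existence}, after enlarging $M$ independently from $a$, the canonical base of the extension can be taken to have dimension exactly $k\rho$.
\end{proposition}
\begin{proof}
Let $q=\tp(a/c)$ be $k$-very ample of codimension $\rho$, with $d=\dim(c)>k\rho$. It suffices to lower $d$ by one. As $c$ is definable over realizations of $q$, it lies in $\dcl(L)$. Put $N=kn+1$. By Proposition \ref{P: existence}, $\tp(c)$ has an $N$-very ample extension $\tp(c/e)$ of codimension $1$.

We claim that $\dim(c/e\bar a)\leq d-1-j\rho$ for any tuple $\bar a$ of $j\leq k$ distinct realizations of $q$. If not, then $\dim(c/e\bar a)=\dim(c/\bar a)=d-j\rho\geq 1$. Let $\bar c$ be a Morley sequence of length $N$ in $\stp(c/e\bar a)$. Its terms are distinct realizations of $\tp(c/e)$, and $\bar c\ind_{\bar a}e$. Hence
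\[\dim(e)-N\geq\dim(e/\bar c)\geq\dim(e/\bar a)\geq\dim(e)-kn,\]
a contradiction.

Now take a model $M'\supseteq Me$ with $M'\ind_ec$. Then $\dim(c/M')=d-1$, and the claim gives the required inequalities for the non-forking extension of $q$ to $M'c$. The case $j=1$ shows that its realizations have dimension $n$ over $M'$, so its codimension is still $\rho$.
\end{proof}

\subsection{Rigidity}

We now prove a converse to Proposition \ref{P: existence}. Let $W\sub\Aa$ be $\0$-definable and strongly minimal, and let $\Gamma_W$ be the group of elementary permutations of $\Aa$ fixing $W$ pointwise. By Fact \ref{F: basic}(4), the elements of $\Gamma_W$ preserve $\acl(b)$ for every $b\in\Aa$. Also, since $\Aa=\acl(W)$, the set $\dcl(bW)$ is the fixed set of the stabilizer of $b$ in $\Gamma_W$. So \eqref{E: cb fixed} gives
\begin{equation}\label{E: cb internal}
\Cb(b/b')\in\dcl(bW)\qquad\text{for all }b,b'\in\Aa.
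\end{equation}
Part (1) of the next lemma extends \cite[Proposition 4.1]{CH}.

\begin{lemma}\label{L: rigidity}
Let $W\sub\Aa$ be $\0$-definable and strongly minimal.
\begin{enumerate}
\item If $\tp(x)$ has a $2$-very ample extension $\tp(x/c)$, then $x\in\dcl(W)$.
\item If $\tp(a/c)$ is a plane curve in $X$ of rank at least $2$, then $c\in\dcl(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (2), let $x$ be as in Lemma \ref{L: dual}. In both cases $c\in\dcl(xW)$ by \eqref{E: cb internal}. We also have $x\in\dcl(cW)$. In case (2) this is \eqref{E: cb internal} again. In case (1), an element of $\Gamma_W$ fixing $c$ sends $x$ to a realization of $\tp(x/c)$ lying in $\acl(x)$, and by $2$-very ampleness this can only be $x$.

Let $x'$ realize $\tp(x/c)$ independently from $x$ over $c$. Then $\dim(xx')=2\dim(x)$, by $2$-very ampleness in case (1) and by Lemma \ref{L: points} in case (2). So $x\ind x'$, while $x\in\dcl(cW)\sub\dcl(x'W)$. By Fact \ref{F: basic}(3), $x\in\dcl(W)$, and then $c\in\dcl(W)$ too.
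\end{proof}

\begin{corollary}\label{C: characterization}
For a strongly minimal set $Z$ non-orthogonal to $X$, the following are equivalent:
\begin{enumerate}
\item $Z$ is very ample.
\item $Z$ is internal to every strongly minimal set non-orthogonal to $X$.
\item $Z$ is internal to $L$.
\end{enumerate}
In particular, a strongly minimal set internal to a very ample one is very ample.
\end{corollary}
\begin{proof}
Enlarge $M$ so that it contains all relevant parameters. Then (1) $\Rightarrow$ (2) is Lemma \ref{L: rigidity}(1), and (3) $\Rightarrow$ (1) is Proposition \ref{P: existence}, both applied to a generic point of $Z^2$. The implication (2) $\Rightarrow$ (3) is clear. For the last statement, take $X$ to be the given very ample set (which is not locally modular), and use transitivity of internality.
\end{proof}

\begin{corollary}\label{C: definable}
Theorem \ref{I: interpolation} holds.
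\end{corollary}
\begin{proof}
Take $X=Y$, and let $M$ contain the parameters of $Z$. By Corollary \ref{C: characterization}, $Z\sub\dcl(L)$.

(1) Let $(\pi,F)$ be as in Theorem \ref{T: interpolation}, and let $S$ be a stationary $\0$-definable set with generic type $\pi$. By Fact \ref{F: basic}(1) and compactness, the bound $\dim(s/\bar z\bar y)\le\dim S-j$ remains true if the hypothesis `$s\models\pi$ and $s\ind z_i$' is weakened to a suitable formula $\theta(s,z_i)$. We may assume that $\theta(s,z)$ implies that $F_s(z)$ is a finite subset of $Y$. Replacing $F$ by $F\wedge\theta$ gives the upper bound. For equality, take $s\ind\bar z$ and $y_i\in F_s(z_i)$. Then \eqref{E: interpolation} forces $\bar y$ to be generic over $\bar z$, and $\dim(s/\bar z\bar y)=\dim S-j$.

(2) Apply Proposition \ref{P: cut} to a generic $a\in Z$, with $\rho=n-m$. Then $c$ is algebraic over any $k$ distinct realizations of $\tp(a/c)$, and $k$ independent realizations have dimension $km+k\rho=kn$. By compactness, a sufficiently strong formula in $\tp(ac)$ defines the required family, indexed by a sufficiently small set in $\tp(c)$. The family can be taken faithful because $c$ is the canonical base.
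\end{proof}

\subsection{Construction of the Quotient}

\begin{theorem}\label{T: quotient}
Suppose $X$ is definable over $A\sub M$. Then there is an $A$-definable equivalence relation $\sim$ on $X$, with finite classes, satisfying (1)--(4) of Theorem \ref{I: quotient}. It is unique up to a finite set.
\end{theorem}
\begin{proof}
Let $a\in X$ be generic, and let $O\sub\acl(a)$ be its finite set of conjugates over $L$. The code of $O$ lies in $\dcl(L)$. It also lies in $\dcl(a)$, since automorphisms preserve $L$. So it equals $f(a)$ for a $\0$-definable finite-to-one function $f$ on $X$. Let $\sim$ be the relation $f(x)=f(x')$. The class of $a$ is exactly $O$.

The set $Y=X/{\sim}$ is strongly minimal and contained in $\dcl(L)$. By Corollary \ref{C: characterization}, both $Y$ and $L$ are very ample, and each is internal to the other. This gives (1) and (2).

\begin{claim}\label{Cl: conjugates}
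If $a\ind B$, then all elements of $O$ are conjugate over $BL$.
\end{claim}
\begin{proof}
The conjugates of $a$ over $BL$ form a subset of $O$, whose code lies in $\acl(a)\cap\dcl(BL)$. By Fact \ref{F: basic}(3) this code lies in $\dcl(L)$, so the subset is all of $O$.
\end{proof}

We prove (3). If $\sim$ refines $E$ outside a finite set, then $X/E$ is internal to $Y$, so it is very ample. Conversely, if $X/E$ is very ample, choose $B$ over which $E$ is defined and such that $X/E\sub\dcl(BL)$. For $a\ind B$, the claim shows that $O$ is contained in the $E$-class of $a$. So $\sim$ refines $E$ outside a finite set.

Property (3) determines $\sim$ up to a finite set, and does not mention $M$. It follows that automorphisms over $A$, in the original language, permute the generic types of the one-dimensional set ${\sim}\sub X^2$. So $\sim$ differs by a finite set from an $A$-definable relation $R$. The elements involved in a failure of reflexivity, symmetry or transitivity of $R$ form a finite $A$-definable set. Making each of them a singleton class turns $R$ into an $A$-definable equivalence relation which agrees with $\sim$ outside a finite set. Such a change does not affect (1)--(4).

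It remains to prove (4). By uniqueness, we may choose $M$ independent from $c=\Cb(C)$ over $A$. Then $c\in\dcl(L)$ by Lemma \ref{L: rigidity}(2). Let $(a_1,a_2)$ be generic in $C$, so that $a_1\ind a_2$. By Claim \ref{Cl: conjugates}, any $a_1'\sim a_1$ is conjugate to $a_1$ over $a_2c$, so $(a_1',a_2)$ is again generic in $C$. The same argument applies to the second coordinate. Thus the set of generic points of $C$ is a union of fibres of $X^2\to Y^2$, which is (4).
\end{proof}

By \cite[Proposition 6.7]{CH}, a strongly minimal set is very ample if and only if a generic subset of its square is the set of points of a definable pseudoplane. So we obtain the following sharpening of Zilber's weak trichotomy theorem.

\begin{corollary}
Every non-locally modular strongly minimal set $X$ has a strongly minimal quotient $Y$ such that a generic subset of $Y^2$ is the set of points of a definable pseudoplane.
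\end{corollary}

\begin{example}
One cannot always take $Y=X$. Let $X$ be $\mathbb C$ with the relations $x^2+y^2=z^2$ and $x^2y^2=z^2$. This structure is not very ample \cite[Example 3.6]{CH}, while its quotient by $x=\pm y$ is a field. So here $\sim$ is the relation $x=\pm y$.
\end{example}

\section{Two Applications}

\subsection{Sets of Higher Dimension}

Theorem \ref{I: interpolation} applies to sets internal to a very ample strongly minimal set. We show that this condition can be tested on curves. For structures interpreted in algebraically closed fields, this is the main step in \cite[Theorem 4.14]{CH}.

\begin{theorem}\label{T: higher}
Let $Z$ be a definable set almost internal to $X$. Then $Z$ is internal to $X/{\sim}$ if and only if every strongly minimal subset of $Z$ is very ample.
\end{theorem}
\begin{proof}
The forward direction is Theorem \ref{I: quotient}(2). For the converse, assume that $Z\sub\Aa$ is $\0$-definable. We show that $Z\sub\dcl(L)$.

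\begin{claim}
Let $N\sub\Aa$ be the algebraic closure of a finite tuple. If $b,b'\in Z$ realize the same type of dimension one over $N$, then $b\in\dcl(b'L)$.
\end{claim}
\begin{proof}
The element $b$ lies in an $N$-definable strongly minimal subset of $Z$. By Corollary \ref{C: characterization}, this subset is the image of a definable partial function $f$ on a power of $L$. Canonical parameters of such functions lie in $\Aa$, so by Fact \ref{F: basic}(2) we may take $f$ to be $N$-definable. Write $b=f(w)$ and $b'=f(w')$, with $\tp(w/N)=\tp(w'/N)$. Suppose $\sigma\in\Gamma_L$ fixes $b'$. Since $\sigma(N)=N$, the function $f^\sigma$ is also $N$-definable, and $f^\sigma(w')=f(w')$. Hence $f^\sigma(w)=f(w)$, that is, $\sigma(b)=b$.
\end{proof}

Let $a_0\in Z$. It is interalgebraic with an independent tuple $(v_1,\dots,v_n)$ of generics of $X$. We replace the $v_i$ one at a time. Given $a_{i-1}$, let $a_iv_i'$ realize the type of $a_{i-1}v_i$ over $N_i=\acl(v'_{<i}v_{>i})$, independently over $N_i$ from everything chosen before. By the claim $a_{i-1}\in\dcl(a_iL)$ for each $i$, so $a_0\in\dcl(a_nL)$. But $a_n\in\acl(v_1'\dots v_n')$ is independent from $a_0$. By Fact \ref{F: basic}(3), $a_0\in\dcl(L)$.
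\end{proof}

\subsection{Very Ampleness and Automorphism Groups}

Let $\CN$ be a countable saturated non-locally modular strongly minimal structure in which $M=\acl(\0)$ is infinite, and let $G=\Aut(\CN/M)$. Then $M$ is an elementary substructure, and $G$ is the group of strong automorphisms. In this subsection $X$ is the universe of $\CN$, and all elements are taken in $\CN^{\mathrm{eq}}$. Call $g\in G$ \emph{bounded} if $\dim(g(b)/b)$ is bounded as $b$ ranges over finite tuples. We use the following case of Lascar's theorem.

\begin{fact}[{\cite[Theorem 2]{Lascar}}]\label{F: Lascar}
Every proper normal subgroup of $G$ consists of bounded automorphisms.
\end{fact}

\begin{theorem}\label{T: simple}
The following are equivalent:
\begin{enumerate}
\item $\CN$ is very ample.
\item The identity is the only bounded element of $G$.
\item $G$ is simple.
\end{enumerate}
\end{theorem}
\begin{proof}
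(2) $\Rightarrow$ (3) is Fact \ref{F: Lascar}.

(3) $\Rightarrow$ (1): The pointwise stabilizer of $L$ is a proper normal subgroup of $G$, so it is trivial. As $X\sub\acl(L)$, this means that $X\sub\dcl(L)$. Now apply Corollary \ref{C: characterization}.

(1) $\Rightarrow$ (2): Let $g$ be bounded. Choose $b$ maximizing $\dim(g(b)/b)$, and let $N=\acl(b,g(b),g^2(b))$. Then $g(y)\in\acl(Ny)$ for all $y\in X$: this follows from maximality if $y\notin\acl(b,g(b))$, and is clear otherwise. By finiteness of dimension, $g$ maps $\acl(Ne)$ onto itself for every finite tuple $e$. The elements of $G$ with this property form a subgroup $G_N$, which is normalized by $\Aut(\CN/N)$.

We have $X\sub\dcl(L)$, so by Proposition \ref{P: existence} there is a $2$-very ample plane curve $\tp(a/c)$ in $X$ over $M$. By a \emph{flag} we mean a realization of $\tp(ac)$ which is independent from $N$.

\begin{claim}\label{Cl: flags}
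If $h\in G_N$ fixes either member of some flag, then $h$ is the identity on $X\setminus N$.
\end{claim}
\begin{proof}
Let $(a,c)$ be any flag. If $h(a)=a$ and $h(c)\neq c$, then $a\in\acl(c,h(c))\sub\acl(Nc)$, which is false. If $h(c)=c$ and $h(a)\neq a$, then $\dim(c/Na)\leq\dim(c/a,h(a))\leq\dim(c)-2$, which is also false. So $h$ fixes both members of a flag or neither. By Lemma \ref{L: points}, any two independent generics of $X^2$ over $N$ form flags with a common $c$. Any two generics are both independent from a third. So if $h$ fixes one generic of $X^2$ over $N$, it fixes all of them.
\end{proof}

\begin{claim}
There are a finite-dimensional algebraically closed set $N'\supseteq N$ and an $N'$-definable function $\phi:X\to X$ which agrees with $g$ on $X\setminus N'$.
\end{claim}
\begin{proof}
Let $(a,c)$ be a flag and $N'=\acl(Na)$. For $\tau\in\Aut(\CN/N')$, the commutator $g^{-1}\tau g\tau^{-1}$ lies in $G_N$ and fixes $a$. By Claim \ref{Cl: flags}, $\tau$ commutes with $g$ on $X\setminus N$. Hence $g(y)\in\dcl(N'y)$ for $y\in X\setminus N'$. One function serves for all such $y$, as $\Aut(\CN/N')$ is transitive on them.
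\end{proof}

By compactness, our curve is the generic member of a $\0$-definable faithful family $\{C_t:t\in T\}$ of curves in $X^2$, all with finite-to-one projections to $X$. For any $t\in T$, the finite-to-one map $\phi\times\phi$ agrees with $g$ on the points of $C_t$ which are generic over $N't$. So it sends all but finitely many points of $C_t$ into $C_{g(t)}$. Thus $g(t)=t$ if and only if $\phi\times\phi$ sends all but finitely many points of $C_t$ into $C_t$. This condition is $N'$-definable, and it holds on $T(M)$. By finite satisfiability, it holds for every $t\in T$ independent from $N'$. So $g$ fixes a member of a flag, and by Claim \ref{Cl: flags} it is the identity on $X\setminus N$.

Finally, let $y\in X\cap N$. Take a $2$-free family $F$ on $X$, a parameter $s\ind N$, and $u\in F_s(y)$. By Fact \ref{F: basic}(2), $s$ is definable over $X\cap\acl(s)$, which is contained in $M\cup(X\setminus N)$. Also $u\notin N$. So $g$ fixes $s$ and $u$, and $u\in F_s(y)\cap F_s(g(y))$. Since $y,g(y)\in N$ and $F$ is $2$-free, $g(y)=y$. Hence $g$ is the identity.
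\end{proof}

\end{document}
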